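\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\PL}{{\cal P}_\Lambda}
\begin{document}

\title{$p$-RIDER SETS ARE $q$-SIDON SETS\\ FOR ALL $q>p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for $1\le p<2$, every $p$-Rider set of characters of a compact
abelian group is a $q$-Sidon set for all $q>p$. This was known for $p=1$ and,
when $1<p<4/3$, for $q>p/(2-p)$. It follows that the Sidon exponent of an
arbitrary set is given by an arithmetical formula, and that a finite union of
$p$-Sidon sets is $q$-Sidon for all $q>p$. As an application, we find the
exponent of the second term in the covering radius of Reed--Muller codes whose
order is proportional to the number of variables.
\end{abstract}

\section{Introduction}

This paper compares the uniform norm of a lacunary polynomial with the average
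of this norm over all arrangements of signs. For Rademacher chaos in symmetric
spaces, a comparison of fixed and random signs is the main tool of Astashkin
\cite{As}. We make such a comparison for general sets of characters. We begin with the
notation.

Let $G$ be a compact abelian group with normalized Haar measure $dx$, and let
$\Gamma$ be its dual, written additively. For $\Lambda\subset\Gamma$, the space
$\PL$ consists of the finite sums $f=\sum_{\gamma\in\Lambda}a_\gamma\gamma$. We
write $\|f\|_r$ for the norm in $L_r(G)$ and $\|\hat f\|_p$ for the $l_p$-norm
of $(a_\gamma)$.
\medskip

{\bf Definition.} Let $1\le p\le2$. The set $\Lambda$ is {\it $p$-Sidon} if, for
some $C$ and all $f\in\PL$,
$$
\|\hat f\|_p\;\le\;C\,\|f\|_\infty.\leqno{(1)}
$$
It is {\it $p$-Rider} if, for some $C$ and all $f\in\PL$,
$$
\|\hat f\|_p\;\le\;C\,\E\,\Big\|\sum_\gamma\theta_\gamma a_\gamma\gamma\Big\|_\infty,
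\leqno{(2)}
$$
where the $\theta_\gamma$ are independent uniform signs.
\medskip

For instance, Littlewood's inequality says that the Rademacher chaos of order
two is $4/3$-Sidon. Clearly (1) implies (2). The right side of (2) does not
increase when terms are deleted, so a finite union of $p$-Rider sets is
$p$-Rider.

The $p$-Rider sets are well understood. A set in $\Gamma$ is
{\it quasi-independent} if its elements satisfy no nontrivial relation with
coefficients $0,\pm1$. Let $\nu(A)$ be the largest cardinality of a
quasi-independent subset of a finite set $A$. For $1\le p<2$ we define $\alpha$
and $b$ by
$$
\frac1p=\frac12+\frac1{2\alpha},\qquad \frac1b=1-\frac1{2\alpha}.
$$
Thus $\alpha=p/(2-p)\ge1$ and $1<b\le2$. The next result is due to
Rodr\'{\i}guez-Piazza \cite{RP}; see also \cite[Section 4]{LLQR}.
\medskip

{\bf Theorem A.} {\it For $1\le p<2$ and $\Lambda\subset\Gamma$, these three
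conditions are equivalent:
\smallskip

$1)$ $\Lambda$ is $p$-Rider;
\smallskip

$2)$ there is $B\ge1$ such that, for all $f\in\PL$ and $r\ge2$,
$$
\|f\|_r\;\le\;B\sqrt r\,\|\hat f\|_b;\leqno{(3)}
$$

$3)$ there is $C$ such that $|A|\le C\nu(A)^\alpha$ for all finite
$A\subset\Lambda\setminus\{0\}$.}
\medskip

Much less is known about $p$-Sidon sets, although they have been studied since
the early seventies \cite{ER}. For $p=1$, Drury \cite{Dr} proved that they are
stable under finite unions, and Rider \cite{Ri} proved that (2) implies (1).
The problem of extending these two theorems to $p>1$ is recorded, for example,
in \cite{Ba,Bl3,LLQR}. The strongest published result that we know is that of
Lef\`evre and Rodr\'{\i}guez-Piazza \cite{LR}.
\medskip

{\bf Theorem B.} {\it If $p<4/3$, then every $p$-Rider set is $q$-Sidon for all
$q>p/(2-p)$.}
\medskip

At $p=4/3$ the bound $p/(2-p)$ reaches the trivial value $2$. For $p\ge4/3$ it
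was not known, as far as we are aware, whether a $p$-Rider set, or a union of
two $p$-Sidon sets, must be $q$-Sidon for even one $q<2$. We settle both
problems at the level of exponents, in the whole range of $p$:
\medskip

{\it If $1\le p<2$, then every $p$-Rider set is $q$-Sidon for all $q>p$.}
\medskip

No $q<p$ is possible in general \cite{Bl1}. We make no claim about the endpoint
$q=p$.

The scheme of the proof resembles that of \cite[Section 3]{As}. There a weak
integrability property is first improved by iteration. Then the signs are made
to depend on an auxiliary variable, Khintchine's inequality is applied in that
variable, and two norms are interchanged by an imbedding of spaces with mixed
norm. Our auxiliary variable is a translation $x\in G$. In Section 2 an
iteration turns (3) into an inequality of Khintchine type in $x$. In Section 3
the interchange of norms controls the error of a truncation.

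Three ingredients have known sources. The truncation is the device behind
M.~Riesz's proof of Bernstein's inequality. Entropy increments of a random walk
are used as in \cite{KV,BDKY}. The idea of testing a polynomial, regarded as a
convolution operator, on short sums of its own frequencies comes from coding
theory \cite{NS,DQI}.

Finally, $H$ denotes Shannon entropy, and logarithms are natural. If
$(a_n^*)_{n\ge1}$ is the non-increasing rearrangement of $(|a_\gamma|)$, we put
$$
\|\hat f\|_{q,\infty}:=\;\max_n\,n^{1/q}a_n^*.
$$
The constants $C,c>0$ may depend on $\Lambda$ and on the fixed parameters
$p,q,\eps$, but on nothing else.

\section{An inequality of Khintchine type}

In this section $\Lambda$ is a $p$-Rider set, $1\le p<2$. We show that the
exponent $b$ in (3) can be moved arbitrarily close to $2$, at the cost of a
higher power of $r$.
\medskip

{\bf Proposition 1.} {\it Let $1\le q<2$. For all $f\in\PL$ and $r\ge2$,}
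$$
\|f\|_r\;\le\;C\,r^{\alpha/2}\,\|\hat f\|_{q,\infty}.\leqno{(4)}
$$

The set $\Lambda\cup(-\Lambda)$ satisfies (3) with $2B$ in place of $B$. We may
therefore assume in the proof that $\Lambda=-\Lambda$. The following lemma says
that a small part of a random relation is almost determined by the rest.
\medskip

{\bf Lemma 1.} {\it Let $A=-A$ be a subset of $\Lambda$ with $N$ elements. Let
$(X_1,\ldots,X_{2k})$ be uniformly distributed on the set of solutions of
$\gamma_1+\cdots+\gamma_{2k}=0$ with $\gamma_i\in A$, and put
$$
H_j=H(X_1,\ldots,X_j\,|\,X_{j+1},\ldots,X_{2k}).
$$
Then, for $1\le j\le2k$,
$$
\frac{H_j}{j}\;\le\;\Big(\frac j{2k}\Big)^{b-1}\log N\,+\,\alpha\log(2kB^2).
\leqno{(5)}
$$

Proof.} Let $2\le j\le2k$, and fix the values of $X_{j+1},\ldots,X_{2k}$. Denote
by $Q$ the conditional law of $(X_1,\ldots,X_j)$. It is carried by the tuples
with a certain fixed sum $t$, and its $j$ marginals are all equal to one law
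$\pi$. The coefficients of $g=\sum_{\gamma\in A}\pi(\gamma)^{1/b}\gamma$ have
$l_b$-norm $1$. By the concavity of the logarithm and (3),
\begin{align*}
H(Q)-\frac jb\,H(\pi)
&=\sum Q(\gamma_1,\ldots,\gamma_j)\,
\log\frac{\prod_{i\le j}\pi(\gamma_i)^{1/b}}{Q(\gamma_1,\ldots,\gamma_j)}\\
&\le\log\widehat{g^j}(t)\;\le\;j\log\|g\|_j\;\le\;j\log(B\sqrt{2k}).
\end{align*}
Now average over $X_{j+1},\ldots,X_{2k}$. The mean of $H(Q)$ is $H_j$. By the
chain rule, the mean of $H(\pi)$ is
$H(X_j\,|\,X_{j+1},\ldots,X_{2k})=H_j-H_{j-1}$. With $D=\alpha\log(2kB^2)$ we
obtain
$$
H_j\;\le\;\frac jb\,(H_j-H_{j-1})+jD\Big(1-\frac1b\Big).
$$
In terms of $\psi_j=H_j/j-D$, this reads
$$
\psi_{j-1}\;\le\;\Big(1-\frac{b-1}{j-1}\Big)\psi_j\qquad(2\le j\le2k).
$$
The factors on the right are nonnegative, and $\psi_{2k}\le\log N$. Hence
$$
\psi_j\;\le\;\log N\,\prod_{i=j}^{2k-1}\Big(1-\frac{b-1}{i}\Big)
\;\le\;\Big(\frac j{2k}\Big)^{b-1}\log N,
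$$
which is (5).
\medskip

{\it Proof of Proposition 1.} Take $A$ as in Lemma 1, and put
$g=\sum_{\gamma\in A}\gamma$. Let $R_j(t)$ be the number of $j$-tuples from $A$
with sum $t$. The number of solutions in Lemma 1 is
$$
E_k:=\;\|g\|_{2k}^{2k}\;=\;\sum_tR_k(t)^2.
$$
Let $1\le j<2k$ and $T=X_1+\cdots+X_j$. Given $X_{j+1},\ldots,X_{2k}$, the tuple
$(X_1,\ldots,X_j)$ is uniformly distributed on a set of cardinality $R_j(T)$.
Therefore $H_j=\E\log R_j(T)$. Also, $\Prob(T=t)=R_j(t)R_{2k-j}(-t)/E_k$. The
inequalities of Jensen and Cauchy--Schwarz give
$$
e^{-H_j/2}\le\E\,R_j(T)^{-1/2}
=\frac1{E_k}\sum_tR_j(t)^{1/2}R_{2k-j}(-t)
\le\frac{(N^jE_{2k-j})^{1/2}}{E_k}.\leqno{(6)}
$$
The numbers $e_k=\log(\|g\|_{2k}^2/N)$ are non-decreasing in $k$ and lie in
$[0,\log N]$. Since $\log E_k=k(e_k+\log N)$, it follows from (6) that
$$
2k\,e_k\;\le\;H_j+(2k-j)\,e_{2k-j}\;\le\;H_j+(2k-j)\,e_{2k}.
$$

Choose $\eps>0$ with $(1+\eps)/2<1/q$, and an integer $m\ge2$ with
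$m^{1-b}\le\eps$. If $k$ is a multiple of $m$, we take $j=2k/m$ and use (5) to
get
$$
e_k\;\le\;\frac1m\Big(\eps\log N+\alpha\log(2kB^2)\Big)
+\Big(1-\frac1m\Big)e_{2k}.
$$
Apply this to $k,2k,4k,\ldots$ in turn. As the sequence $(e_k)$ is bounded,
\begin{align*}
e_k&\le\sum_{i=0}^\infty\frac1m\Big(1-\frac1m\Big)^i
\Big(\eps\log N+\alpha\log(2^{i+1}kB^2)\Big)\\
&=\eps\log N+\alpha\log(2^mkB^2).
\end{align*}
Thus $\|g\|_{2k}\le Ck^{\alpha/2}N^{(1+\eps)/2}$ whenever $m$ divides $k$.

An $L_{2k}$-norm does not decrease when the coefficients are replaced by
majorants of their moduli. Let $A\subset\Lambda$ be any finite set, and let
$r\ge2$. We use the last estimate for $A\cup(-A)$, with $k$ the least multiple
of $m$ such that $2k\ge r$. This yields
$$
\Big\|\sum_{\gamma\in A}a_\gamma\gamma\Big\|_r
\;\le\;C\,r^{\alpha/2}\,|A|^{(1+\eps)/2}\max_{\gamma\in A}|a_\gamma|.\leqno{(7)}
$$

Now arrange the terms of $f\in\PL$ by decreasing modulus. The block of terms
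with numbers in $[2^i,2^{i+1})$ has at most $2^i$ members, and their
coefficients are at most $2^{-i/q}\|\hat f\|_{q,\infty}$ in modulus. Apply (7)
to each block and sum over $i\ge0$. The series converges by the choice of
$\eps$, and (4) follows.
\medskip

{\bf Corollary 1.} {\it Let $0<\eps\le1/2$. If $f\in\PL$ has at most $N$ terms,
then for $r\ge2$
$$
\|f\|_r\;\le\;C\,r^{\alpha/2}N^\eps\,\|f\|_2.\leqno{(8)}
$$

Proof.} Take $1/q=1/2+\eps$ in (4) and note that $a_n^*\le n^{-1/2}\|f\|_2$.

\section{From random signs to arbitrary signs}

We can now state the main result in full.
\medskip

{\bf Theorem 1.} {\it Let $1\le p<2$ and $\Lambda\subset\Gamma$. The conditions
below are equivalent, and every $p$-Rider set satisfies them:
\smallskip

$1)$ $\Lambda$ is $q$-Sidon for all $q\in(p,2)$;
\smallskip

$2)$ $\Lambda$ is $q$-Rider for all $q\in(p,2)$;
\smallskip

$3)$ for each $\beta>p/(2-p)$, the ratio $|A|/\nu(A)^\beta$ is bounded over the
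nonempty finite sets $A\subset\Lambda\setminus\{0\}$.}
\medskip

{\bf Remark 1.} Condition 1) trivially implies 2), and Theorem A shows that 2)
and 3) are equivalent. A $p$-Rider set satisfies 2). So only
$2)\Rightarrow1)$ needs a proof. It will follow from an estimate of weak type.
\medskip

{\bf Proposition 2.} {\it Let $\Lambda$ be $p$-Rider and $1\le p<q<2$. For all
$f\in\PL$,}
$$
\|\hat f\|_{q,\infty}\;\le\;C\,\|f\|_\infty.
$$

The proof requires three lemmas. The first two collect standard facts about
Schur multipliers, which we use in the following form.
\medskip

{\bf Definition.} Let $m(t,s)$ be a function on the product of two finite
subsets of $\Gamma$. We write $\|m\|_S\le M$ if
$$
m(t,s)=\int\varphi_\omega(t)\,\psi_\omega(s)\,d\mu(\omega),
$$
where $|\varphi_\omega|\le1$, $|\psi_\omega|\le1$, and $\mu$ is a complex
measure of total variation at most~$M$.
\medskip

Such bounds multiply when the functions are multiplied pointwise. In what
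follows, $u$ and $v$ are nonnegative finitely supported functions on $\Gamma$
with
$$
\sum_tu(t)^2=\sum_sv(s)^2=1.
$$
The variables $t$ and $s$ run over the supports of $u$ and $v$, respectively.
\medskip

{\bf Lemma 2.} {\it Let $f=\sum a_\gamma\gamma$ be a polynomial. If
$\|m\|_S\le M$, then
$$
\Big|\sum_{t,s}a_{s-t}\,u(t)v(s)\,m(t,s)\Big|\;\le\;M\,\|f\|_\infty.\leqno{(9)}
$$
If $r\ge2$ and the supports of $u$ and $v$ each have at most $e^r$ elements,
then
$$
\Big|\sum_{t,s}a_{s-t}\,u(t)v(s)\Big|\;\le\;e\,\|f\|_r.\leqno{(10)}
$$

Proof.} For (9) it is enough to consider $m(t,s)=\varphi(t)\psi(s)$ with
$|\varphi|,|\psi|\le1$. The sum then equals $\int fh\,dx$, where
$$
h(x)=\sum_tu(t)\varphi(t)\,t(x)\cdot\sum_sv(s)\psi(s)\,\overline{s(x)}.
$$
By Parseval's identity, $\|h\|_1\le1$, and (9) follows. Under the assumption on
the supports we also have $\|h\|_\infty\le e^r$. Hence
$\|h\|_{r/(r-1)}\le e$, and H\"older's inequality gives (10).
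\medskip

{\bf Lemma 3.} {\it $1)$ If $\xi_t,\eta_s$ are vectors in a real Euclidean space
and $\delta>0$, then $\|\exp(-|\eta_s-\xi_t|^2/\delta^2)\|_S\le1$.
\smallskip

$2)$ If $\varphi,\psi$ are real functions, then
$\|(1-|\psi(s)-\varphi(t)|)_+\|_S\le1$.
\smallskip

$3)$ For each $\rho>0$ there is a continuous $\chi:\mathbb C\to\mathbb C$ such
that $\|\chi(\psi(s)-\varphi(t))\|_S\le2\rho$ for all complex functions
$\varphi,\psi$, and
$$
|\chi(z)-z|\;\le\;2\rho^{1-n}|z|^n\qquad(z\in\mathbb C,\ n\ge1).\leqno{(11)}
$$

Proof.} The functions $\exp(-|z|^2/\delta^2)$ and $(1-|z|)_+$ are Fourier
transforms of probability measures. This proves 1) and 2). For 3), consider the
triangular wave
$$
\tau(y)=\frac8{\pi^2}\sum_{j=0}^\infty\frac{(-1)^j}{(2j+1)^2}\,
\sin\frac{(2j+1)\pi y}2 .
$$
It equals $y$ on $[-1,1]$, and the moduli of its Fourier coefficients add up
to $1$. Put
$$
\chi(z)=\rho\,\tau({\rm Re}\,z/\rho)+i\rho\,\tau({\rm Im}\,z/\rho).
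$$
Then the bound $2\rho$ holds. Moreover, $\chi(z)=z$ for $|z|\le\rho$, and
$|\chi(z)-z|\le2|z|$ for all $z$. This implies (11).
\medskip

The last lemma supplies the functions on which $f$ will be tested. It involves
only a set of frequencies and does not depend on any signs.
\medskip

{\bf Lemma 4.} {\it Let $\Lambda$ be $p$-Rider, and let $A\subset\Lambda$ have
$N\ge N_0$ elements, where $N_0$ depends only on $\Lambda$ and $p$. Then there
exist
\smallskip

$1)$ numbers $2\le r\le N^{1/\alpha}$ and
$0<\delta\le CN^{-1/(2\alpha)}\log^{3/2}N$;
\smallskip

$2)$ functions $u,v$ as above, each supported on at most $e^r$ points;
\smallskip

$3)$ vectors $\xi_t,\eta_s\in\mathbb R^A$ and a function $K$ with $\|K\|_S\le1$
and
$$
0\le K(t,s)\le\exp(-|\eta_s-\xi_t|^2/\delta^2),
$$
such that
$$
\sum_{t}\sum_{\gamma\in A}u(t)v(t+\gamma)K(t,t+\gamma)
\big(\eta_{t+\gamma}(\gamma)-\xi_t(\gamma)\big)\;\ge\;\frac{\sqrt N}{\log N}.
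\leqno{(12)}
$$

Proof.} With $B$ from (3), put
$$
L=\Big\lfloor\frac{N^{1/\alpha}}{2e^5B^2\log N}\Big\rfloor,\qquad
r=2L\log N,\qquad\delta=\frac{\log N}{\sqrt L}.
$$
For large $N$ we have $L\ge1$, and 1) holds.

Let $X_1,X_2,\ldots$ now be independent and uniformly distributed on $A$, and
let $S_j=X_1+\cdots+X_j$. The numbers $H(X_1\,|\,S_j)$ lie in $[0,\log N]$.
Hence there is an $\ell$ with $L\le\ell<2L$ such that
$$
H(X_1\,|\,S_{\ell+1})-H(X_1\,|\,S_\ell)\;\le\;\frac{\log N}{L}.
$$
Write $T=S_\ell$ and $S=S_{\ell+1}$, and define nonnegative $u,v,\xi_t,\eta_s$ by
$$
u(t)^2=\Prob(T=t),\qquad\xi_t(\gamma)^2=\Prob(X_1=\gamma\,|\,T=t),
$$
$$
v(s)^2=\Prob(S=s),\qquad\eta_s(\gamma)^2=\Prob(X_1=\gamma\,|\,S=s).
$$
The supports of $u$ and $v$ have at most $N^{2L}=e^r$ points, and $\xi_t,\eta_s$
are unit vectors. If $u(t)>0$ and $\gamma\in A$, then $v(t+\gamma)>0$. By
symmetry, $X_1$ may be replaced by $X_{\ell+1}$ in the definition of $\eta_s$.
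Therefore
$$
v(t+\gamma)\,\eta_{t+\gamma}(\gamma)\;=\;u(t)/\sqrt N\qquad(\gamma\in A).
\leqno{(13)}
$$

Given $(T,S)$, the variable $X_1$ has the law $\xi_T^2$. The squared Hellinger
distance between two laws does not exceed their relative entropy, so
$$
\E\,|\eta_S-\xi_T|^2\le\E\log\frac{\xi_T(X_1)^2}{\eta_S(X_1)^2}
=H(X_1|S)-H(X_1|T)\le\frac{\delta^2}{\log N}.\leqno{(14)}
$$

Next, put $y(t,s)=\log\big(u(t)^2/v(s)^2\big)$. By (10) and (3), applied to
$\sum_{\gamma\in A}\gamma$, and by the choice of $L$,
$$
\E\,e^{-y(T,S)/2}=\frac1N\sum_t\sum_{\gamma\in A}u(t)v(t+\gamma)
\le eB\sqrt r\,N^{-1/(2\alpha)}\le e^{-3/2}.
$$
Jensen's inequality now gives
$$
\E\,y(T,S)\;\ge\;3.\leqno{(15)}
$$

Define $K=K_1K_2$, where
$$
K_1(t,s)=\exp\Big(-\frac{|\eta_s-\xi_t|^2}{\delta^2}\Big),\qquad
K_2(t,s)=\Big(1-\Big|1-\frac{y(t,s)}{\log N}\Big|\Big)_+.
$$
Lemma 3 shows that 3) holds. If $s-t\in A$, then $y(t,s)\le\log N$ by (13), and
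so $K_2(t,s)=y(t,s)_+/\log N$.

It remains to estimate the two parts of the sum in (12). By (13), the part
containing $\eta$ equals $\sqrt N\,\E K(T,S)$. From (14) and (15),
$$
\E K(T,S)\;\ge\;\E K_2(T,S)-\E\big(1-K_1(T,S)\big)\;\ge\;\frac{3-1}{\log N}.
$$
In the part containing $\xi$ we use $u(t)v(s)=u(t)^2e^{-y(t,s)/2}$ and the
inequality $y_+e^{-y/2}\le1$. This part is therefore at most
$$
\frac1{\log N}\sum_tu(t)^2\sum_{\gamma\in A}\xi_t(\gamma)\;\le\;\frac{\sqrt N}{\log N}.
$$
Subtracting, we obtain (12).
\medskip

{\it Proof of Proposition 2.} Let $f=\sum a_\gamma\gamma\in\PL$ be nonzero.
Choose $N$ so that
$$
M:=\;\|\hat f\|_{q,\infty}=N^{1/q}\lambda,\qquad\lambda=a_N^*.
$$
Let $A\subset\Lambda$ be a set of $N$ characters with $|a_\gamma|\ge\lambda$.
Since $\lambda\le\|f\|_\infty$, there is nothing to prove when $N$ is less than
a constant. We may thus assume that $N$ is large, and take
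$r,\delta,u,v,\xi,\eta,K$ from Lemma 4. Put
$$
\eps=\frac13\Big(\frac1p-\frac1q\Big),\qquad n=\lceil1/\eps\rceil,\qquad
\rho=N^{2\eps}\delta,
$$
and let $\chi$ be the function given by Lemma 3 for this $\rho$.

For $x\in G$ define
$$
w_x(t,s)=\sum_{\gamma\in A}\big(\eta_s(\gamma)-\xi_t(\gamma)\big)\,
\frac{\lambda}{a_\gamma}\,\overline{\gamma(x)},
$$
and, for any function $m(t,s)$,
$$
\Phi_x(m)=\sum_t\sum_{\gamma:\,v(t+\gamma)>0}a_\gamma\gamma(x)\,u(t)v(t+\gamma)\,
K(t,t+\gamma)\,m(t,t+\gamma).
$$
The inner sum is over the whole spectrum of $f$, not only over $A$.

For fixed $x$, the function $w_x$ has the form $\psi(s)-\varphi(t)$. Hence
$\|K\chi(w_x)\|_S\le2\rho$. Applying (9) to the translate $f(x+\cdot)$, we get
$$
|\Phi_x(\chi(w_x))|\;\le\;2\rho\,\|f\|_\infty\qquad(x\in G).\leqno{(16)}
$$
On the other hand, the integral of $a_\gamma\gamma(x)w_x(t,s)$ over $G$ equals
$\lambda(\eta_s(\gamma)-\xi_t(\gamma))$ for $\gamma\in A$, and it vanishes for
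$\gamma\notin A$. Thus the signs of the coefficients disappear, and (12) gives
$$
\int_G\Phi_x(w_x)\,dx\;\ge\;\frac{\lambda\sqrt N}{\log N}.\leqno{(17)}
$$

To compare (16) with (17), let $\mu$ be the measure which gives the pair $(t,s)$
the mass $|a_{s-t}|u(t)v(s)$. Apply (10) and (4) to $\sum|a_\gamma|\gamma$. The
total mass of $\mu$ then satisfies
$$
\|\mu\|\;\le\;C\,r^{\alpha/2}M\;\le\;C\sqrt N\,M.\leqno{(18)}
$$
For fixed $(t,s)$, the function $x\mapsto\overline{w_x(t,s)}$ belongs to $\PL$
and has at most $N$ terms. Its $L_2$-norm is at most $d=|\eta_s-\xi_t|$. By (8),
used with the fixed exponent $n$,
$$
K(t,s)\int_G|w_x(t,s)|^n\,dx\;\le\;C\,N^{n\eps}d^n e^{-d^2/\delta^2}
\;\le\;C\,(N^\eps\delta)^n.
$$
This is a bound for $K^{1/n}w$ in the mixed norm space $L_\infty(\mu)[L_n(G)]$.
As in \cite[Lemma 1]{As}, Fubini's theorem turns it into a bound in $L_n$ of the
product measure. Together with (11) and (18), it gives
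\begin{align*}
\int_G|\Phi_x(\chi(w_x)-w_x)|\,dx
&\le2\rho^{1-n}\int_G\int K|w_x|^n\,d\mu\,dx\\
&\le C\rho\,N^{-n\eps}\sqrt N\,M\;\le\;C\rho M.
\end{align*}
Combining this with (16) and (17), we find that
$$
\frac{\lambda\sqrt N}{\rho\log N}\;\le\;2\|f\|_\infty+CM.\leqno{(19)}
$$

By the bound for $\delta$ in Lemma 4, the left side of (19) is at least
$$
cM\,N^{\frac12+\frac1{2\alpha}-\frac1q-2\eps}\log^{-5/2}N\;=\;
cM\,N^\eps\log^{-5/2}N.
$$
For all sufficiently large $N$ this exceeds $(C+2)M$, where $C$ is the constant
in (19). Then $M\le\|f\|_\infty$, which completes the proof.
\medskip

{\it Proof of Theorem 1.} Suppose that 2) holds, and let $p<q<2$. Choose
$p<p_1<q_1<q$. The set $\Lambda$ is $p_1$-Rider, so Proposition 2 gives
$a_n^*\le Cn^{-1/q_1}\|f\|_\infty$ for all $f\in\PL$. The series
$\sum n^{-q/q_1}$ converges, and hence $\Lambda$ is $q$-Sidon. In view of
Remark 1, this is all that was required.
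\medskip

The {\it Sidon exponent} $\sigma(\Lambda)$ is the infimum of those $p\in[1,2]$
for which $\Lambda$ is $p$-Sidon. Let $d(\Lambda)\in[1,\infty]$ be the infimum of
those $\beta\ge1$ for which $|A|/\nu(A)^\beta$ is bounded over the nonempty
finite sets $A\subset\Lambda\setminus\{0\}$. The equivalence of 1) and 3) in
Theorem 1 can be restated as follows.
\medskip

{\bf Corollary 2.} {\it For every $\Lambda\subset\Gamma$,
$$
\sigma(\Lambda)=\frac{2\,d(\Lambda)}{d(\Lambda)+1},
$$
where the right side is read as $2$ if $d(\Lambda)=\infty$.}
\medskip

For subsets of a Rademacher chaos of fixed order, a formula of this form, with
the combinatorial dimension in place of $d(\Lambda)$, is due to Blei \cite{Bl2}.
\medskip

{\bf Corollary 3.} {\it For all $\Lambda_1,\Lambda_2\subset\Gamma$,
$$
\sigma(\Lambda_1\cup\Lambda_2)=\max\{\sigma(\Lambda_1),\sigma(\Lambda_2)\}.
$$
In particular, a finite union of $p$-Sidon sets, $1\le p<2$, is $q$-Sidon for
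all $q>p$.
\medskip

Proof.} The left side is clearly at least the right side. If both sets are
$p$-Sidon with $p<2$, then their union is $p$-Rider, and Theorem 1 applies.
\medskip

We close with an application to codes. The Reed--Muller code $RM(d,m)$ consists
of the polynomials of degree at most $d$ on $\mathbb F_2^m$. Its covering radius
$\varrho(d,m)$ is the largest Hamming distance from a function
$\mathbb F_2^m\to\mathbb F_2$ to the code; for earlier estimates see \cite{CL}.
Let $h(\beta)=-\beta\log_2\beta-(1-\beta)\log_2(1-\beta)$. The next statement
shows that the sphere covering bound has the correct exponent.
\medskip

{\bf Corollary 4.} {\it If $d_m/m\to\beta\in(0,1/2)$, then
$$
\varrho(d_m,m)\;=\;2^{m-1}-2^{(1+h(\beta))m/2+o(m)}.
$$

Proof.} Let $G_m$ be the additive group of $RM(d_m,m)$. For $d_m\ge1$, the
formula $\gamma_z(P)=(-1)^{P(z)}$, $z\in\mathbb F_2^m$, defines $2^m$ distinct
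nontrivial characters of $G_m$. As $G_m$ contains the constant $1$, we have
$\varrho(d_m,m)=2^{m-1}-c_m/2$, where
$$
c_m=\min_{\theta_z=\pm1}\Big\|\sum_z\theta_z\gamma_z\Big\|_\infty.
$$
Random signs and the usual bound for a maximum of subgaussian variables give
$$
c_m\le(2^{m+1}\log|G_m|)^{1/2}=2^{(1+h(\beta))m/2+o(m)}.
$$

For the opposite estimate, fix $0<\beta'<\beta$ and $\alpha>1/h(\beta')$. Choose
$m_0\ge1$ so that $d_m\ge\beta'm$ for $m\ge m_0$. We use the following fact
\cite{KS,BHL}. If $Z\subset\mathbb F_2^m$ and $|Z|\ge2^k$, then the restrictions
to $Z$ of the polynomials of degree at most $d$ form a space of dimension at
least $\sum_{i\le d}\binom ki$.

Take $2^k\le|Z|<2^{k+1}$ and $m\ge m_0$. By this fact, the set
$\{\gamma_z:z\in Z\}$ contains at least
$$
\binom{k}{\lfloor\beta'k\rfloor}\;\ge\;c\,|Z|^{1/\alpha}
$$
characters that are linearly independent over $\mathbb F_2$. Here $c$ depends
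only on $\beta'$ and $\alpha$.

Let $\Lambda$ consist of all the $\gamma_z$, $m\ge m_0$, regarded as characters
of $\prod_{m\ge m_0}G_m$. Independent sets coming from different factors have an
independent union, and the function $t^{1/\alpha}$ is subadditive. Hence
$\Lambda$ satisfies condition 3) of Theorem A. By Theorem 1, for each $q$ with
$1/2<1/q<1/2+1/(2\alpha)$ we have $c_m\ge c\,2^{m/q}$ for all $m\ge m_0$. It
remains to let $1/q$ approach $(1+h(\beta))/2$, which the choice of $\beta'$ and
$\alpha$ allows.
\medskip

{\bf Remark 2.} Lemma 4 uses (3) only for the single polynomial
$\sum_{\gamma\in A}\gamma$. That information alone would not suffice for
Proposition 2. Consider the function $f(z,y)=y_z$ on
$\mathbb F_2^m\times\{-1,1\}^{\mathbb F_2^m}$. It has $N=4^m$ coefficients, all
of modulus $N^{-1/2}$. Its spectrum $A$ is a union of $\sqrt N$ independent sets
of cardinality $\sqrt N$, so $\sum_{\gamma\in A}\gamma$ satisfies (3) with
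$p=4/3$ and an absolute constant. Nevertheless $\|f\|_\infty=\|f\|_2=1$. Such
examples are excluded by Proposition 1, which uses (3) on all subsets of
$\Lambda$.

\end{document}
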